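\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\elli}{\mathcal{A}_{|D|}}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Fibrations and the existence of generalized complex structures]{Boundary Lefschetz fibrations and the existence of generalized complex structures}
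\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total space of a four-dimensional boundary Lefschetz fibration carries a stable generalized complex structure exactly when it is almost complex. This removes the hypotheses on the fibre class, on co-orientability and on the index from the existence theorem of Cavalcanti, Klaasse and Witte. We then show that the fibration cannot be dispensed with: there are closed almost complex four-manifolds which carry no generalized complex structure of any kind.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Generalized complex four-manifolds}
A manifold with a generalized complex structure \cite{H03,Gua11} is almost complex, and it has long been asked whether there is any further obstruction (see the introduction of \cite{CG09} and the questions closing \cite{Tor12}). In dimension four, the surgeries of \cite{CG07,CG09,Tor12,GH16} and the connected sums of \cite{CKW20a} give generalized complex structures on many manifolds which are neither complex nor symplectic. These structures are \emph{stable}: they are symplectic away from a union of tori, along which they degenerate in the mildest possible way.

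Recently Cavalcanti and Wensink \cite{CW26} found almost complex four-manifolds which admit neither a stable structure nor one of constant type. Their result does not cover all generalized complex structures, whose type may change along a curve with arbitrary singularities and multiplicities.

\subsection{Boundary Lefschetz fibrations}
Boundary Lefschetz fibrations $f\colon (M^4,D)\to(N^2,\partial N)$ were introduced in \cite{CK18} as a source of stable structures. They are Lefschetz fibrations whose torus fibres collapse to circles over the boundary of the base. In \cite{CKW20b} the base is allowed to have corners, over which the surface $D=f^{-1}(\partial N)$ crosses itself. Each connected component of $D$ has a \emph{parity}, or index, equal to $\pm1$. For a smooth component it records whether the component is co-orientable.

The main theorem of Cavalcanti, Klaasse and Witte \cite[Theorem 3.23]{CKW20b} gives a self-crossing stable structure on $M$ if the fibre class is non-zero in $H_2(M\backslash D;\rr)$, the locus $D$ is co-orientable, and every component of $D$ has parity $1$. Fibrations over the disc were classified by Behrens, Cavalcanti and Klaasse \cite{BCK18}. Their list shows that over the disc these hypotheses hold whenever $M$ is almost complex. Over other surfaces this fails, and there are almost complex total spaces on which no fibration satisfies the hypotheses (Example~\ref{ex:lens}).

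\subsection{Results}
We determine which total spaces are generalized complex, and we show that the answer does not extend to all four-manifolds.

\subsubsection*{Existence}
The first result has no hypothesis on the fibration.

\begin{namedtheorem}[Theorem~\ref{th:main}]
Let $f\colon(M^4,D)\to(N^2,\partial N)$ be a boundary Lefschetz fibration on a closed oriented manifold, possibly with self-crossings. The following are equivalent:
\begin{enumerate}
\item $M$ admits a stable generalized complex structure;
\item $M$ admits an almost complex structure;
\item $1-b_1(M)+b_2^+(M)$ is even;
\item the product of the parities of the connected components of $D$ is $1$.
\end{enumerate}
\end{namedtheorem}

The hypothesis on the fibre class turns out to be automatic when $D\neq\emptyset$ (Lemma~\ref{lem:essential}). The substance of the theorem is that components of parity $-1$ can be cancelled in pairs. A Klein bottle cannot be part of a type change locus, so this cannot be done by a Gompf--Thurston argument on the given fibration. We use the Farey tessellation to find paths in the base along which we can either move parity or split off a simple piece. The pieces which still contain Klein bottles are mapping tori of involutions, and we treat those with open books.

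\subsubsection*{Non-existence}
One would like to delete the fibration from the equivalence of (1) and (2). This is impossible, even if all generalized complex structures are allowed.

\begin{namedtheorem}[Theorem~\ref{th:none}]
Let $Y$ be a fake projective plane and let $S$ be a rational homology four-sphere, for instance $S^4$. Then $\overline{Y}\#(S^1\times S^3)\#S$ is almost complex, but it admits no generalized complex structure, for any twisting three-form and either orientation.
\end{namedtheorem}

To our knowledge these are the first almost complex manifolds shown to have no generalized complex structure. The last step of the proof follows the strategy of \cite{CW26}: pass to a closed symplectic manifold and find an exceptional sphere in it. The new points are a choice of manifold which forces the type change locus to have arithmetic genus one, and a procedure which removes the singularities and multiplicities of such a locus (Proposition~\ref{prop:stabilise}).

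\subsection*{Organisation of the paper}
Section~\ref{sec:forms} recalls the symplectic description of stable structures and proves a filling lemma. Section~\ref{sec:blf} collects what we need about boundary Lefschetz fibrations. Section~\ref{sec:sums} constructs stable structures on circle sums and mapping tori. We prove Theorem~\ref{th:main} in Section~\ref{sec:existence} and Theorem~\ref{th:none} in Section~\ref{sec:none}.

\section{Stable forms and torus fillings}\label{sec:forms}
In this section we fix terminology and explain how to extend a symplectic form over a torus as a stable structure. Structures on an oriented manifold are required to induce its orientation, unless we say otherwise.

\subsection{Stable forms}
A generalized complex structure on a four-manifold $M$, twisted by a closed three-form $H$, is determined by its canonical line bundle $K\subset\wedge^\bullet T^*_\cc M$. Taking the part of degree zero defines the anticanonical section of $K^*$. Where this section is non-zero, $K$ is spanned by $e^{B+i\omega}$ with $\omega$ symplectic. The structure is \textbf{stable} if the section is transverse to zero. If $M$ is closed, its zero set $D$, the \textbf{type change locus}, is then a possibly empty union of disjoint tori.

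In suitable polar coordinates $(r,\theta)$ normal to $D$, the form $\omega$ is \emph{elliptic}: it lies in the algebra generated by smooth forms, $d\log r$ and $d\theta$. These are the forms of the Lie algebroid $\elli$ of vector fields preserving the ideal $\langle r^2\rangle$. The \emph{elliptic residue} of a two-form is its coefficient of $d\log r\wedge d\theta$ along $D$. It vanishes on exact forms.

We call an elliptic two-form \textbf{stable} if it is closed, nondegenerate on $\elli$, has zero elliptic residue, and $D$ is co-orientable. By \cite[Theorem 3.7]{CG17}, the stable forms are exactly the forms $\omega$ which arise from stable generalized complex structures.

Our local model is the map to the upper half-plane $\mathbb{H}=\{(s,y):y\geq0\}$ given by
\begin{equation}\label{eq:model}
\pi\colon\rr\times\cc\times S^1\to\mathbb{H},\qquad \pi(s,z,\beta)=(s,|z|^2),\qquad z=re^{i\theta}.
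\end{equation}
A \emph{log area form} on $\mathbb{H}$ is a positive smooth multiple of $ds\wedge d\log y$.

\begin{definition}
A circle $c\subset D$ is \textbf{standard} for a stable form $\omega$ if it has a neighbourhood $\pi^{-1}(V)$ in which $c=\pi^{-1}(0)$, the elliptic ideal is $\langle r^2\rangle$, and
\[
\omega=\lambda\,d\theta\wedge d\beta+\pi^*\omega_V
\]
for a constant $\lambda>0$ and a log area form $\omega_V$.
\end{definition}

The signs of the two terms can always be corrected by reversing $\beta$ or $s$. The nearby parallel circles $\pi^{-1}(s,0)$ are standard as well.

\subsection{Filling in tori}
We will repeatedly use the neighbourhood theorem for hypersurfaces. It says that two symplectic manifolds can be glued along any orientation-reversing diffeomorphism of boundary components which matches the restricted two-forms.

\begin{definition}
A boundary component $P$ of a symplectic four-manifold $(W,\omega)$ is \textbf{linear} if it can be identified with $\rr^3/\zz^3$ in such a way that $\vartheta\wedge\omega|_P$ is nowhere zero for some constant one-form $\vartheta$.
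\end{definition}

\begin{lemma}\label{lem:collar}
If $P$ is linear, then after attaching a symplectic collar the restriction of $\omega$ to the boundary becomes the constant form $\bar\omega$ cohomologous to $\omega|_P$. Moreover $\bar\omega\neq0$.
\end{lemma}
\begin{proof}
Write $\bar\omega=\omega|_P+d\nu$, and choose the sign of $\vartheta$ so that $\vartheta\wedge\omega|_P>0$. The constant form $\vartheta\wedge\bar\omega$ has the same integral, so it is positive too. Let $\psi\colon[0,T]\to[0,1]$ be $0$ near $0$ and $1$ near $T$. The closed form $\omega|_P+d(\psi\nu)+dt\wedge\vartheta$ on $[0,T]\times P$ has square
\[
2\,dt\wedge(\vartheta+\psi'\nu)\wedge\big((1-\psi)\,\omega|_P+\psi\,\bar\omega\big).
\]
This is positive if $\psi'$ is small, which we arrange by taking $T$ large.
\end{proof}

Let $T\subset M$ be a torus with trivial tubular neighbourhood $\nu T$, and let $c\subset T$ be an essential simple closed curve. The \textbf{rim torus} $R_c\subset\partial\nu T$ is the normal circle bundle over $c$. The next lemma is a variant of the surgeries of \cite{CG07,GH16}.

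\begin{lemma}\label{lem:fill}
Let $\omega$ be a symplectic form on an outer collar of $\partial\nu T$ for which $\partial\nu T$ is linear, and suppose that $\int_{R_c}\omega\neq0$. Then $\omega$ extends over $\nu T$ as a stable form with type change locus $T$, for which $c$ is standard.
\end{lemma}
\begin{proof}
Choose coordinates $(s,\beta,re^{i\theta})$ on $\nu T=T^2\times\mathbb{D}^2$ with $c=\{s=0,\,r=0\}$. Every diffeomorphism of $T^3$ is isotopic to a linear one. By Lemma~\ref{lem:collar} we may therefore assume, after shrinking $\nu T$, that $\omega|_{\partial\nu T}$ is constant in the coordinates $(s,\beta,\theta)$. Its coefficient $\lambda$ of $d\theta\wedge d\beta$ is non-zero by hypothesis, so it equals $\lambda(d\theta+a\,ds)\wedge(d\beta+b\,ds)$ for some $a,b\in\rr$. The forms
\[
\lambda(d\theta+a\,ds)\wedge(d\beta+b\,ds)\pm ds\wedge d\log r
\]
are stable on $\nu T$. One of them induces the correct orientation, and we glue it to $\omega$. The coordinates $\theta+as$ and $\beta+bs$, defined near $s=0$, show that $c$ is standard.
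\end{proof}

\section{Boundary Lefschetz fibrations}\label{sec:blf}
In this section we recall the topology of boundary Lefschetz fibrations and refine the known construction of compatible stable forms.

\subsection{Vanishing cycles and monodromy}\label{sec:cycles}
Let $M$ be a closed connected oriented four-manifold and $N$ a compact oriented surface with corners. A \textbf{boundary Lefschetz fibration} is a map $f\colon M\to N$ which is a Lefschetz fibration over the interior of $N$ and, near each point of $D=f^{-1}(\partial N)$, has one of the forms
\[
(x_1^2+x_2^2,\,x_4)\qquad\text{or}\qquad(x_1^2+x_2^2,\,x_3^2+x_4^2).
\]
As in \cite[Section 3.4]{CKW20b} we assume that the fibres are connected, which is no loss of generality. If $D\neq\emptyset$, the regular fibre $F$ is a torus.

A smooth connected component of $D$ has \textbf{parity} $1$ if it is co-orientable and $-1$ otherwise. A component with crossings is co-orientable, and its parity is the product of the signs of its crossings. By the elliptic--elliptic trade \cite[Theorem 5.3]{CKW20b}, $M$ also admits a boundary Lefschetz fibration whose base has no corners, with the same parities.

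Suppose now that $N$ has no corners and $D\neq\emptyset$. We use the following facts from \cite[Section 5]{CK18} and \cite[Section 2]{BCK18}. Near the fibre over a point of $\partial N$, the map $f$ is isomorphic to the model \eqref{eq:model}. A \textbf{slope} is a primitive element of $H_1(F;\zz)$ up to sign, and two slopes are \textbf{dual} if they form a basis. Each component $e$ of $\partial N$ has a \textbf{vanishing cycle} $a_e$, the slope which bounds a disc normal to $D$. The monodromy along $e$ is
\[
\varepsilon_e\,t_{a_e}^{k_e},\qquad k_e\in\zz,
\]
where $t_a$ is the Dehn twist along $a$ and $\varepsilon_e$ is the parity of $f^{-1}(e)$. We call $e$ \textbf{odd} if $\varepsilon_e=-1$, that is, if $f^{-1}(e)$ is a Klein bottle. The fibres over the points of $e$ are mutually isotopic circles, the \textbf{boundary fibres} of $e$.

By a \emph{path} we mean an embedded arc in $N$, transverse to $\partial N$, whose interior consists of regular values. A path from $\partial N$ to $\partial N$, or from $\partial N$ to a Lefschetz critical value, is \textbf{parallel} if the vanishing cycles at its ends agree after transport along it. It is \textbf{dual} if they are dual.

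Let $\gamma$ be a path with both ends on $\partial N$. Over a collar of $\gamma$, the map $f$ is the product of an interval with $L=f^{-1}(\gamma)\to\gamma$. Here $L$ is the union of two solid tori $\{|z|\leq1\}\times S^1$, on each of which $f=|z|^2$, and the gluing map can be taken linear. There are two special cases.
\begin{itemize}
\item If $\gamma$ is parallel, then $L=S^2\times S^1$ and $f|_L$ is the restriction of \eqref{eq:model} over a semicircle.
\item If $\gamma$ is dual, then $L=S^3\subset\cc^2$ and $f|_L=|z_1|^2$.
\end{itemize}
In all cases $L$ has an orientation-preserving involution $\tau$, given by $(z,\beta)\mapsto(\bar z,-\beta)$ on both solid tori. It preserves $f$ and acts as $-1$ on $H_1(F)$.

\subsection{Compatible structures}
The following lemma shows that the hypothesis of homological essentiality in \cite[Theorem 3.23]{CKW20b} always holds when $D\neq\emptyset$. Over the disc this was observed in \cite{BCK18}.

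\begin{lemma}\label{lem:essential}
Let $X$ be a Lefschetz fibration with closed connected fibres and finitely many critical points over the interior of a compact connected surface with non-empty boundary. Then $[F]\neq0$ in $H_2(X;\rr)$.
\end{lemma}
\begin{proof}
Up to homotopy, $X$ is obtained by attaching two-cells to an $F$-bundle $X_0$ over a wedge of circles. Hence $H_2(X_0)\to H_2(X)$ is injective. By the Wang sequence, the kernel of $H_2(F)\to H_2(X_0)$ is spanned by the classes $h_*[F]-[F]$, where $h$ is a monodromy. These vanish because $h$ preserves orientation.
\end{proof}

\begin{proposition}\label{prop:compatible}
Suppose that $N$ has no corners, that $\partial N\neq\emptyset$, and that no component of $\partial N$ is odd. Then $M$ has a stable form for which each component of $\partial N$ has a standard boundary fibre.
\end{proposition}
\begin{proof}
Fix a log area form $\omega_N$ on $N$, and let $\varphi$ be the map of Lie algebroids induced by $f$. By Lemma~\ref{lem:essential} we may apply \cite[Theorem 7.1]{CK18}, in the form given in \cite[Theorem 3.21]{CKW20b}. It provides a closed elliptic two-form $\eta$, positive on $\ker\varphi$, such that $\eta+Cf^*\omega_N$ is stable for all large constants $C$. Moreover $\eta$ lies in the complex of elliptic forms with zero radial residue, which computes the cohomology of the complement of $D$ \cite[Lemma 2.13]{CKW20b}.

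Take a half-disc $V$ around a point of $\partial N$, over which $f$ is the model \eqref{eq:model}. Let $\eta_0=\lambda\,d\theta\wedge d\beta$ have the same integral over $F$ as $\eta$. Since $f^{-1}(V)\backslash D$ retracts onto $F$, we have $\eta-\eta_0=d\alpha$ over $V$ for an elliptic one-form $\alpha$. Let $\psi$ be the pull-back of a cut-off function supported in $V$ and equal to $1$ near the centre, and put $\eta'=\eta-d(\psi\alpha)$.

On $\ker\varphi$ we have $\eta'=(1-\psi)\eta+\psi\eta_0$, which is positive. Hence $\eta'+Cf^*\omega_N$ is nondegenerate for large $C$. It still has zero elliptic residue, and the fibre over the centre of $V$ is standard. We do this once for each component of $\partial N$.
\end{proof}

\section{Circle sums and mapping tori}\label{sec:sums}
In this section we give two constructions of stable forms which need not be compatible with a fibration.

\subsection{Circle sums}
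Let $c_i\subset M_i$, for $i=1,2$, be embedded circles in two oriented four-manifolds. A \textbf{circle sum} of $M_1$ and $M_2$ is obtained by removing tubular neighbourhoods of the $c_i$ and gluing the resulting copies of $S^2\times S^1$ by any orientation-reversing diffeomorphism.

\begin{lemma}\label{lem:sum}
Suppose that $c_i$ is standard for a stable form $\omega_i$ on $M_i$. Then every circle sum along $c_1$ and $c_2$ has a stable form which is a positive constant multiple of $\omega_i$ outside an arbitrarily small neighbourhood of $c_i$.
\end{lemma}
\begin{proof}
Scale $\omega_2$ so that the two constants $\lambda$ agree. Rescale $s$ and $z$ so that both standard charts contain the preimage of the half-disc of radius $2$. Remove the preimages of the closed half-discs of radius $1/2$, and glue the parts over the remaining half-annuli by
\[
\Phi(s,z,\beta)=\Big(-\frac{s}{n},\,\frac{z}{\sqrt n},\,\beta\Big),\qquad n=s^2+|z|^4.
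\]
This map preserves $d\theta\wedge d\beta$ and the ideal $\langle r^2\rangle$. It covers the orientation-preserving diffeomorphism $(s,y)\mapsto(-s,y)/(s^2+y^2)$ of the half-annulus. Patch the two log area forms with a partition of unity on the glued base. Adding $\lambda\,d\theta\wedge d\beta$ to the pull-back of the result gives a closed nondegenerate elliptic form with zero elliptic residue.

The same construction works if we compose $\Phi$ with any product of the maps
\[
\tau(s,z,\beta)=(s,\bar z,-\beta),\qquad G(s,z,\beta)=(s,e^{i\beta}z,\beta),
\]
since these preserve $\pi$ and $d\theta\wedge d\beta$. They generate the orientation-preserving mapping class group of $S^2\times S^1$ \cite{Glu62}, so we obtain every circle sum.

The gluing identifies two circles of $D_1$ with two circles of $D_2$. It either preserves the co-orientations along both, or reverses them along both. In the second case we reverse the co-orientation of $D_2$. Thus the new locus is co-orientable.
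\end{proof}

\subsection{Mapping tori of involutions}
We use Alexander's theorem for open books \cite{Sun93,Pav11}: every link in a closed oriented three-manifold with an open book can be isotoped to miss the binding and to be transverse to the pages.

\begin{proposition}\label{prop:torus}
Let $h\neq\mathrm{id}$ be an orientation-preserving involution of a closed connected oriented three-manifold $L$, and let $c_1,\dots,c_n$ be loops in $L$. Then the mapping torus
\[
L_h=(L\times\rr)/\big((x,s+1)\sim(hx,s)\big),
\]
with either orientation, has a stable form with disjoint standard circles freely homotopic to the $c_j$.
\end{proposition}
\begin{proof}
The quotient map $q\colon L\to Q=L/h$ is a double cover of a closed oriented three-manifold, branched over a possibly empty link $\Lambda$. Move the $c_j$ so that $q$ maps them diffeomorphically to disjoint knots $\bar c_j\subset Q\backslash\Lambda$. Choose an open book $\kappa\colon Q\backslash B\to S^1$ whose pages are transverse to $\Lambda$ and the $\bar c_j$, and whose binding $B$ misses them.

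Remove thin tubular neighbourhoods of $B$ and the $\bar c_j$ to obtain a compact manifold $Q_0$, such that $\kappa$ is a submersion on $Q_0$ and on $\partial Q_0$. Put $L_0=q^{-1}(Q_0)$, and write $\kappa$ also for $\kappa\circ q$. This is an $h$-invariant fibration of $L_0$, because $\Lambda$ is transverse to the pages.

Every component of a fibre has non-empty boundary, so the fibres have exact area forms. As in \cite{TW75}, a partition of unity on $S^1$ gives a one-form $\alpha$ on $L_0$ with $d\kappa\wedge d\alpha>0$. After averaging, $\alpha$ is $h$-invariant. The only relation among the boundary tori in $H_2(Q_0;\rr)$ is that their sum vanishes, and $B\neq\emptyset$. Hence there is a closed two-form $\eta$ on $Q_0$ with non-zero integral over the torus around each $\bar c_j$. For small $\epsilon>0$,
\[
\omega=\pm\,ds\wedge d\kappa+d\alpha+\epsilon\,q^*\eta
\]
is a symplectic form on the mapping torus $W$ of $h|_{L_0}$. The sign selects the orientation.

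Each component of $\partial W$ is a finite cover of a component of $\partial Q_0\times S^1$. On a component of $\partial Q_0$, choose angle coordinates in which $d\kappa$ is constant, and a constant one-form $\vartheta$ with $\vartheta\wedge d\kappa\neq0$. Then $\vartheta\wedge\omega=\pm\vartheta\wedge ds\wedge d\kappa$ on $\partial W$, so $\partial W$ is linear.

The complement of $W$ consists of trivial tubular neighbourhoods of tori lying over the $\bar c_j$ and the components of $B$. The rim torus over $c_j\times\{0\}$ has non-zero area by the choice of $\eta$. For $x\in q^{-1}(B)$, the image of $\{x\}\times[0,2]$ is an essential simple closed curve in its torus. Its rim torus has non-zero area because $d\kappa$ has non-zero integral over a meridian of $B$. Lemma~\ref{lem:fill} now extends $\omega$ over all these tori, and it makes the $c_j$ standard.
\end{proof}

\begin{corollary}\label{cor:annulus}
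Let $f\colon M\to N$ be a boundary Lefschetz fibration without Lefschetz critical points over an annulus without corners. Then the two components of $\partial N$ have the same parity, and $M$ has a stable form with disjoint standard circles freely homotopic to boundary fibres of the two components.
\end{corollary}
\begin{proof}
Let $\varepsilon t_a^k$ be the monodromy along one boundary component. Both parities equal $\varepsilon$, the sign of its trace. If $\varepsilon=1$ we use Proposition~\ref{prop:compatible}, so let $\varepsilon=-1$.

Cutting along a path across the annulus exhibits $M$ as the mapping torus of a diffeomorphism $\Phi$ of $L$ which preserves both solid tori. A diffeomorphism of a solid torus fixing the boundary is isotopic to the identity relative to the boundary. Hence the isotopy class of $\Phi$ is determined by its action on $H_1(F)$.

If $k=0$, then $\Phi$ is isotopic to the involution $\tau$. If $k\neq0$, then $a$ is the only invariant slope, so the two vanishing cycles agree. Then $L=S^2\times S^1$, with $S^2\subset\rr\times\cc$, and $\Phi$ is isotopic to $\tau G^j$ with $j=\pm k$. All reflections of $S^2$ are isotopic, so $\tau G^j$ is isotopic to
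\[
h(s,z,\beta)=(-s,e^{ij\beta}z,-\beta),
\]
which is an involution. In both cases we apply Proposition~\ref{prop:torus} to the two boundary fibres contained in $L$.
\end{proof}

\section{Existence of stable structures}\label{sec:existence}
In this section we find special paths in the base of a fibration and use them to prove the existence theorem by induction.

\subsection{Paths in the base}
The proof of the next result pulls back the edges of a tree, in the manner of Dunwoody's tracks \cite{Dun85}. It is close in spirit to the chart description of genus one Lefschetz fibrations in \cite{KMMW05}.

\begin{proposition}\label{prop:paths}
Suppose that $N$ has no corners and that $k_e\neq0$ for every component $e$ of $\partial N$. Suppose also that no parallel path joins a component of $\partial N$ to a different component or to a critical value. Then any two components of $\partial N$ are connected by a chain of dual paths.
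\end{proposition}
\begin{proof}
The \emph{Farey tessellation} has the slopes as vertices, the dual pairs as edges, and the pairwise dual triples as triangles. Its dual graph $\mathcal{T}$ is a tree, on which $-1$ acts trivially. The triangles with a given vertex $a$ form a line $\ell_a\subset\mathcal{T}$. The twist $t_a$ translates $\ell_a$ by one step, and this orients $\ell_a$.

Let $N^\circ$ be the complement in $N$ of small open discs around the critical values with essential vanishing cycle. The other critical values have trivial monodromy on $H_1(F)$ and can be avoided by any path, so we ignore them. The trees of the fibres form a flat bundle over $N^\circ$. Every boundary circle $e$ of $N^\circ$, with its boundary orientation, has a vanishing cycle $a_e$ and monodromy $\pm t_{a_e}^{k_e}$ with $k_e\neq0$. On the \emph{Lefschetz circles}, those around critical values, $k_e$ takes one common value, with $|k_e|=1$.

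Define a \emph{chart} to be a compact properly embedded one-manifold $\Gamma\subset N^\circ$, together with a flat assignment of a Farey triangle to each point of $N^\circ\backslash\Gamma$, such that:
\begin{itemize}
\item the triangles on the two sides of a point of $\Gamma$ are distinct and share an edge, called the \emph{label} of $\Gamma$ at that point;
\item along each boundary circle $e$, the triangles lie on $\ell_{a_e}$ and move monotonically along it.
\end{itemize}
Thus $e$ meets $\Gamma$ in exactly $|k_e|$ points, and the direction of motion along $\ell_{a_e}$ is determined by the sign of $k_e$.

Charts exist. Indeed, choose a section of the bundle of trees over each $e$ which runs monotonically along $\ell_{a_e}$. These sections extend over $N^\circ$ because $\mathcal{T}$ is contractible. Make the extension transverse to the midpoints of the edges of $\mathcal{T}$, and let $\Gamma$ be the preimage of the midpoints.

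\smallskip
\emph{Step 1. For every arc of a chart, the vanishing cycles at its ends are the two different vertices of its label.}
Let the arc have ends on $e$ and $e'$. Both $a_e$ and $a_{e'}$ are vertices of the label. Suppose that they agree. The oriented boundary of $N^\circ$ crosses the arc in opposite directions at its two ends, so it traverses the same line $\ell_{a_e}$ in opposite directions. Hence $k_ek_{e'}<0$. It follows that $e\neq e'$ and that $e$ and $e'$ are not both Lefschetz circles. The arc then gives a parallel path of the excluded kind.

\smallskip
\emph{Step 2. There is a chart without closed components.}
Cut $N^\circ$ along $\Gamma$. Each boundary circle of a resulting piece is either a copy of a closed component of $\Gamma$, or a polygon whose sides alternate between arcs of $\Gamma$ and segments of $\partial N^\circ$. Suppose that $\Gamma$ has a closed component. Since $N^\circ$ is connected, some piece $R$ has boundary circles of both kinds.

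Walk along a polygon in $\partial R$, transporting the triangle $\Delta$ assigned to $R$. By monotonicity, the arcs before and after a segment of $e$ are labelled by the two different edges of $\Delta$ through $a_e$. By Step~1, each arc leads from one vertex of its label to the other. So any three consecutive arcs, counted with repetition if the polygon is short, carry all three edges of $\Delta$.

Join a closed component in $\partial R$ to the polygon by an embedded arc in $R$. Drag the endpoint along the polygon, spiralling in a collar so that the arc stays embedded. We can stop on an arc of $\Gamma$ whose label equals the transported label of the closed component. Take the band sum of these two components of $\Gamma$, and assign to the band the other triangle adjacent to their common label. The result is a chart with one closed component fewer.

\smallskip
\emph{Step 3. Conclusion.}
Take a chart without closed components. If two different components of $\partial N$ meet the same piece, we join them by a path in that piece. The two vanishing cycles are vertices of one triangle, so the path is parallel or dual. By hypothesis it is dual.

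Let $\mathcal{E}$ be the set of components of $\partial N$ connected to a given one by chains of dual paths, and let $\mathcal{R}$ be the set of pieces which meet a member of $\mathcal{E}$. We have just seen that every component of $\partial N$ meeting a piece in $\mathcal{R}$ belongs to $\mathcal{E}$.

Consider an arc of $\Gamma$ bordering some $R\in\mathcal{R}$. If it ends on a Lefschetz circle, then $R$ lies on both of its sides, since that circle meets $\Gamma$ only once. Otherwise it ends on a member of $\mathcal{E}$, and the piece on its other side meets that member too. Thus $\mathcal{R}$ is closed under adjacency and contains every piece. Hence $\mathcal{E}$ contains every component of $\partial N$.
\end{proof}

\subsection{Cancelling odd components}
The statement about standard circles below is included to make the induction work.

\begin{proposition}\label{prop:induction}
Suppose that $N$ has no corners, that $\partial N\neq\emptyset$, and that the number of odd components of $\partial N$ is even. Then $M$ has a stable form with disjoint standard circles $c_e$, one for each component $e$ of $\partial N$, such that $c_e$ is freely homotopic to a boundary fibre of $e$.
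\end{proposition}
\begin{proof}
We use induction on the number of components of $\partial N$ plus the number of Lefschetz critical points. If there are no odd components, Proposition~\ref{prop:compatible} applies. Otherwise $\partial N$ has at least two components, and there are two cases.

\smallskip
\emph{Case 1. The hypotheses of Proposition~\ref{prop:paths} fail.}
Then there is a path $\gamma$ from a component $e$ of $\partial N$ to a critical value or different component $e'$, such that $\gamma$ is parallel or $e'$ is a component with $k_{e'}=0$. In either situation the monodromy around $e'$ fixes the slope obtained by transporting $a_e$ along $\gamma$. So the frontier $\delta$ of a thin regular neighbourhood of $\gamma\cup e'$ is a parallel path from $e$ to itself.

Cut $M$ along $f^{-1}(\delta)=S^2\times S^1$, and cap off both sides with the model \eqref{eq:model} over a half-disc. We obtain boundary Lefschetz fibrations $f_i\colon M_i\to N_i$ for $i=1,2$. Here $N_2$ is a disc with one critical value or an annulus with none. The manifold $M$ is a circle sum of $M_1$ and $M_2$ along boundary fibres of the two new boundary components $e_i\subset\partial N_i$.

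The sign by which the monodromy acts on the vanishing cycle is multiplicative, so $\varepsilon_e=\varepsilon_{e_1}\varepsilon_{e_2}$. If $N_2$ is a disc, its monodromy is a Dehn twist and $\varepsilon_{e_2}=1$. If it is an annulus, then $\varepsilon_{e_2}=\varepsilon_{e'}$. In both cases $f_1$ has an even number of odd components. The proposition holds for $f_1$ by induction, and for $f_2$ by Proposition~\ref{prop:compatible} or Corollary~\ref{cor:annulus}.

Homotopic circles in a four-manifold are isotopic. After pulling back the two stable forms by isotopies, we may thus assume that the sum is taken along the standard circles $c_{e_1}$ and $c_{e_2}$. Apply Lemma~\ref{lem:sum} in neighbourhoods which miss the other standard circles and a parallel copy of $c_{e_1}$. That copy serves as $c_e$. By general position the required homotopies can be chosen to miss $c_{e_1}$ and $c_{e_2}$, so they persist in $M$.

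\smallskip
\emph{Case 2. The hypotheses of Proposition~\ref{prop:paths} hold.}
Let $\gamma$ be a dual path between two different components of $\partial N$. Cut $M$ along $f^{-1}(\gamma)=S^3$ and reglue by $\tau(z_1,z_2)=(\bar z_1,\bar z_2)$. Since $\tau$ preserves $f$, we obtain a new boundary Lefschetz fibration over $N$. Since $\tau\in SO(4)$, its total space is diffeomorphic to $M$, by a map which is the identity outside a collar of the sphere. In particular the homotopy classes of the boundary fibres are unchanged.

The monodromy of a loop is multiplied by $-1$ for each crossing with $\gamma$. So the parities of the two components joined by $\gamma$ change, and the other parities do not. The transport of slopes is unaffected, so dual paths remain dual.

Now pair off the odd components, and perform this operation along chains of dual paths connecting the pairs. This gives a fibration on $M$ without odd components, to which Proposition~\ref{prop:compatible} applies.
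\end{proof}

\begin{theorem}\label{th:main}
Let $f\colon(M^4,D)\to(N^2,\partial N)$ be a boundary Lefschetz fibration on a closed oriented manifold, possibly with self-crossings. The following are equivalent:
\begin{enumerate}
\item $M$ admits a stable generalized complex structure;
\item $M$ admits an almost complex structure;
\item $1-b_1(M)+b_2^+(M)$ is even;
\item the product of the parities of the connected components of $D$ is $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ hold for all closed four-manifolds \cite{Gua11,GS99}. For the others we may assume, by the elliptic--elliptic trade, that $N$ has no corners.

$(4)\Rightarrow(1)$. If $D\neq\emptyset$, this is Proposition~\ref{prop:induction}. Let $D=\emptyset$. If $[F]\neq0$ in $H_2(M;\rr)$, then $M$ is symplectic by Gompf's theorem \cite[Section 10.2]{GS99}. Otherwise $F$ is a torus, since the Euler class of the vertical tangent bundle evaluates to $\chi(F)$ on $F$. By Lemma~\ref{lem:essential}, Gompf's construction still gives a symplectic form $\omega$, positive on the fibres, on the complement $W$ of a neighbourhood $F\times\mathbb{D}^2$ of a regular fibre. The boundary of $W$ is linear: take for $\vartheta$ the angle form of $\partial\mathbb{D}^2$. If all rim tori had zero area, $[\omega]$ would extend to a class on $M$ which is non-zero on $F$. So some rim torus has non-zero area, and Lemma~\ref{lem:fill} applies.

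$(3)\Rightarrow(4)$. Suppose that the product of the parities is $-1$. The sphere $S^4$ has a boundary Lefschetz fibration over the disc whose locus is a Klein bottle \cite[Example 6.11]{CKW20b}. Let $M'$ be its fibre sum with $M$ along regular fibres. Then $M'$ satisfies (4), hence (1), and hence (3). But $\chi(M')=\chi(M)+2$, and $\sigma(M')=\sigma(M)$ by Novikov additivity. Since $1-b_1+b_2^+=(\chi+\sigma)/2$, condition (3) fails for $M$.
\end{proof}

\begin{remark}[Compatibility]
If $D\neq\emptyset$, Lemma~\ref{lem:essential} and \cite[Theorem 3.23]{CKW20b} give an elliptic symplectic form compatible with $f$ without any hypothesis. It induces a self-crossing stable structure when all parities are $1$. By Theorem~\ref{th:main}, this is the case whenever $\partial N$ is connected and $M$ is almost complex. In general compatibility cannot be required in (1), because a type change locus is co-orientable.
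\end{remark}

\begin{example}\label{ex:lens}
Let $M$ be the mapping torus of $\tau$ on a lens space $L(p,q)$ with $p\geq3$. It fibres over the annulus with two odd components, so it has a stable structure. It has $b_1=1$ and $b_2=0$, and its fundamental group $\zz/p\rtimes\zz$ is not abelian.

No fibration on $M$ satisfies the hypotheses of \cite[Theorem 3.23]{CKW20b}. Indeed, such a fibration would have $D\neq\emptyset$, because $b_2=0$. It would have no corners or Lefschetz critical points, because $\chi(M)=0$ counts them \cite[Remark 6.13]{CKW20b}. Its base would be a disc or an annulus, because $b_1=1$. Over a disc, $\pi_1(M)$ is a quotient of $\pi_1(F)$. Over an annulus with $D$ co-orientable, $M$ is the mapping torus of a diffeomorphism of $L$ which preserves the oriented core of a solid torus, and so acts trivially on the cyclic group $\pi_1(L)$. In both cases $\pi_1(M)$ would be abelian.
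\end{example}

\section{Almost complex manifolds without generalized complex structures}\label{sec:none}
In this section we consider arbitrary generalized complex structures on a closed connected four-manifold $M$, and we prove the non-existence theorem.

\subsection{The type change locus}
The type of a structure is either $1$ everywhere, or it takes values in $\{0,2\}$ \cite{Gua11}. Bailey's theorem \cite{Bai13} states that a point of type $2$ has a neighbourhood with complex coordinates $(x,y)$ in which, after a real $B$-field transformation, $K$ is spanned by
\[
h+dx\wedge dy,\qquad h\text{ holomorphic}.
\]
We call these \emph{Bailey charts}. Where $h\neq0$, the symplectic form is $\omega=\im(dx\wedge dy/h)$.

By the identity theorem, a structure of even type either has type $2$ everywhere, so that $M$ is a complex surface, or is \textbf{generically symplectic}. In the second case the set $Z$ of points of type $2$ is compact, and it is a complex curve in each Bailey chart.

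The complex structure on $TM|_Z$ does not depend on the chart, since it is the one which the generalized complex structure induces on $(TM\oplus T^*M)/T^*M$. It extends to an almost complex structure $J$ on $M$. To see this, choose a maximal positive definite complex subbundle of $TM\oplus T^*M$ and project it to $TM$, conjugating if the sign convention requires it.

Thus $Z$ is a finite union of irreducible components $C$, each the image of a compact Riemann surface $\tilde C$. Each has a \textbf{multiplicity} $m\geq1$, the order of vanishing of the anticanonical section at its generic point. Distinct components intersect positively. Replacing the singular points of $C$ by their Milnor fibres gives the adjunction formula
\begin{equation}\label{eq:adjunction}
2p_a(C)-2=C\cdot C-\langle c_1(J),C\rangle,\qquad p_a(C)=g(\tilde C)+\sum_p\delta_p,
\end{equation}
where $\delta_p$ is the delta invariant of the singular point $p$.

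Bailey charts need not fit together to a complex structure near $Z$. The next lemma shows that they do so to leading order. Let $C$ be a connected component of $Z$ which is a smooth torus of multiplicity $m$, and let $dw$ be a nowhere zero holomorphic one-form on $C$. Identify a neighbourhood of $C$ with a neighbourhood of the zero section in its normal bundle $E$. Let $\mathsf{m}_t$ be multiplication by $t>0$ on $E$, and let $R$ be the radial vector field.

\begin{lemma}\label{lem:limit}
As $t\to0$, the forms $\omega_t=t^{m-1}\mathsf{m}_t^*\omega$ converge smoothly on compact subsets of $E\backslash C$ to a symplectic form $\omega_0$.
\begin{itemize}
\item If $m=1$, then $\iota_R\omega_0=\im(u\,dw)$ for a constant $u\neq0$.
\item If $m\geq2$, there are local fibrewise linear coordinates $z$ on $E$, unique up to $(m-1)$-th roots of unity, such that $\omega_0=\im(z^{-m}dz\wedge dw)$.
\end{itemize}
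\end{lemma}
\begin{proof}
In a Bailey chart we may assume that $C=\{x=0\}$, that $dy$ restricts to $dw$ on $C$, and that $\omega=\im\big(v(x,y)\,x^{-m}dx\wedge dy\big)$ with $v$ holomorphic and nowhere zero. Then $t^{-1}\mathsf{m}_t^*x$ converges to the fibrewise linear function $\zeta=dx|_E$, and $\mathsf{m}_t^*y$ converges to $w$. So the limit exists, and locally
\[
\omega_0=\im\big(v(0,w)\,\zeta^{-m}d\zeta\wedge dw\big),\qquad\iota_R\omega_0=\im(u\,dw),\qquad u=v(0,w)\,\zeta^{1-m}.
\]
The second formula shows that $u$ does not depend on the chart. If $m=1$, then $u$ is a holomorphic function on $C$, hence constant. If $m\geq2$, define $z$ by $z^{1-m}=u$. Then $\omega_0=\im\big(\frac{1}{1-m}du\wedge dw\big)$, which is the stated form.
\end{proof}

\subsection{Removing singularities and multiplicities}
The following result extends the smoothing of nodes in \cite{CKW20a} to cusps and to multiple curves, in the case of genus one.

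\begin{proposition}\label{prop:stabilise}
Suppose that $M$ has a generically symplectic generalized complex structure for which every connected component of $Z$ is irreducible with $p_a=1$. Then $M$ admits a stable generalized complex structure with the same orientation.
\end{proposition}
\begin{proof}
\emph{Step 1. Singular points.}
A singular component $C$, of multiplicity $m$, is a sphere with one singular point, and $\delta=1$ there. This point is a node or an ordinary cusp. Take a Bailey chart on a small ball around it in which $C=\{h=0\}$, with $h=xy$ or $h=y^2-x^3$. Then $K$ is spanned by $h^m+\mu'$ for a holomorphic volume form $\mu'$.

Let $\Sigma$ be a thin closed spherical shell near the boundary of the ball. Then $C\cap\Sigma$ consists of one or two annuli. Near each of them we have holomorphic coordinates $(\xi,t)$ on the product of an annulus and a disc. Here $t=h$, while $\xi$ is $x$ or $y$ for the node, and $\xi=y/x$ for the cusp. Write $\mu'=dt\wedge v(\xi,t)\,d\xi$.

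Up to a factor $2\pi i$, the coefficient of $\xi^{-1}$ in $v$ is the period of the holomorphic form $\mu'/dh$ over a boundary circle of the Milnor fibre $\{h=t\}$. For the cusp there is only one such circle, so the coefficient vanishes by Stokes' theorem. In this case we put $P=1$. For the node, write $\mu'=\sum a_{jk}x^jy^k\,dx\wedge dy$. The two coefficients are then $\pm P(t)$, where $P(t)=\sum a_{jj}t^j$ and $P(0)\neq0$. In both cases $K$ is spanned by
\[
\rho_0=\Theta(h)+\mu,\qquad\Theta(t)=t^m/P(t),\qquad\mu=\mu'/P(h),
\]
and for $\mu$ the coefficient of $\xi^{-1}$ is independent of $t$. Integrating the other terms of the Laurent series in $\xi$, we find a closed holomorphic one-form $\varpi$ near $C\cap\Sigma$ with $\mu=dh\wedge\varpi$.

Define a real vector field $V$ near $C\cap\Sigma$ by $dh(V)=1$ and $\varpi(V)=0$, and cut it off outside a smaller neighbourhood of $C\cap\Sigma$. For small $\epsilon$, its flow $\Phi_\epsilon$ satisfies $\Phi_\epsilon^*h=h+\epsilon$ and $\Phi_\epsilon^*\mu=\mu$ on a fixed neighbourhood of $C\cap\Sigma$. Hence
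\[
\rho_\epsilon=\Phi_\epsilon^*\big(\Theta(h-\epsilon)+\mu\big)
\]
equals $\rho_0$ on that neighbourhood. On the rest of $\Sigma$ the function $h$ is bounded away from zero. Therefore
\[
\beta_\epsilon=\Phi_\epsilon^*\Big(\frac{\mu}{\Theta(h-\epsilon)}\Big)-\frac{\mu}{\Theta(h)}
\]
extends by zero to a smooth closed complex two-form on $\Sigma$, which tends to zero with $\epsilon$. On $\Sigma$, the forms $\rho_\epsilon$ and $e^{\beta_\epsilon}\rho_0$ span the same line. Since $H^2(\Sigma)=0$, we can write $\beta_\epsilon=d\nu_\epsilon$ with $\nu_\epsilon\to0$.

Let $\psi$ be $0$ near the inner boundary of $\Sigma$ and on the ball it encloses, and $1$ near the outer boundary. The spinor $e^{-d(\psi\nu_\epsilon)}\rho_\epsilon$ is pure and integrable, since these properties are preserved by closed complex two-forms. It converges to $\rho_0$, so it is nondegenerate for small $\epsilon$. Near the outer boundary of $\Sigma$ it spans $K$. We have thus obtained a new generalized complex structure on $M$.

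In the ball, the new anticanonical section is a unit times $\Phi_\epsilon^*(h-\epsilon)^m$. So $C$ has been replaced by a smooth torus, along which the section vanishes to constant order $m$. A holomorphic function whose order is constant along its zero set is locally a power of a submersion. Hence this torus is a smooth curve of multiplicity $m$ in the new Bailey charts.

\smallskip
\emph{Step 2. Multiplicities.}
Now let $C$ be a smooth torus of multiplicity $m\geq2$, and use the coordinates of Lemma~\ref{lem:limit}. Let $A=\frac i2dw\wedge d\bar w$. For small $a\in\cc$ and $b,c\in\rr$, consider on $\{|z|\leq2\}\subset E$ the spinor
\[
e^{ibA}\Big(\frac{z(z^{m-1}-c)}{1+a(z^{m-1}-c)}+dz\wedge dw\Big).
\]
The line it spans is unchanged when $z$ is multiplied by an $(m-1)$-th root of unity. So it defines a generalized complex structure, which is stable if $c\neq0$. Its symplectic form is
\[
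\omega_{a,b,c}=\im\Big(\frac{dz\wedge dw}{z(z^{m-1}-c)}\Big)+\im\Big(a\,\frac{dz}{z}\wedge dw\Big)+bA,
\]
and $\omega_{0,0,0}=\omega_0$.

Consider the shell $\Sigma=\{1\leq|z|\leq2\}\cong T^3\times[1,2]$. The first term is exact on $\Sigma$, because $dz/(z(z^{m-1}-c))$ has a primitive which is a power series in $z^{1-m}$. The classes of the other two terms range over all of $H^2(\Sigma;\rr)\cong\rr^3$. Since $\omega_t\to\omega_0$, we can choose $a(t),b(t)\to0$ so that $\omega_{a(t),b(t),t}$ is cohomologous to $\omega_t$ on $\Sigma$. Their difference tends to zero, so it has a primitive which tends to zero.

For small $t$, cutting off this primitive gives a symplectic form on $\Sigma$ which equals $\omega_{a(t),b(t),t}$ near $|z|=1$ and $\omega_t$ near $|z|=2$. Multiplying by $t^{1-m}$ and pushing forward by $\mathsf{m}_t$, we replace $\omega$ near $C$ by a stable form. Doing this at every multiple component gives a stable form on $M$.
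\end{proof}

\subsection{Exceptional classes}
The next argument is of the kind used in \cite{CW26}. We give a full proof of the statement we need.

\begin{proposition}\label{prop:sphere}
Suppose that $M$ has a stable structure whose type change locus $D$ is non-empty and has trivial normal bundle. If $2\chi(M)+3\sigma(M)<0$, then the image of $\pi_2(M)\to H_2(M;\zz)$ contains a class of square $-1$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:limit} to a component $C$ of $D$. On the unit circle bundle $C\times S^1\subset E$, the one-form $\vartheta=\iota_R\omega_0$ is constant, and $\vartheta\wedge\omega_0=\frac12\iota_R\omega_0^2$ is nowhere zero. So $\vartheta\wedge\omega_t$ is nowhere zero for small $t$. Hence the complement $W$ of a thin tubular neighbourhood of $D$ has linear boundary.

Perturb $\omega$ on $W$ to make its class rational, and apply Lemma~\ref{lem:collar}. On each boundary component, $\omega$ is now a non-zero constant form with rational kernel. So that component is a product $F\times S^1$, with $\omega$ pulled back from an area form on the torus $F$. Glue in $F\times\Sigma$ with a product symplectic form, where $\Sigma$ is a torus with one hole.

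The result is a closed symplectic manifold $X$. Each cap $F\times\Sigma$ has $b_2^+=2$, so $b_2^+(X)\geq2$. Both $F\times\Sigma$ and $T^2\times\mathbb{D}^2$ have $\chi=\sigma=0$, so the canonical class satisfies $K_X^2=2\chi(M)+3\sigma(M)<0$.

By Taubes' theorems \cite{Tau94,Tau96}, $K_X$ is a Seiberg--Witten basic class, and $X$ contains a symplectic sphere $S$ of square $-1$. The reflection in $[S]$ is induced by a diffeomorphism, so $K_X-2[S]$ is basic as well. By the adjunction inequality \cite[Theorem 2.4.8]{GS99}, every basic class vanishes on an essential torus of square zero. Thus $S\cdot F=0$ for the fibre $F$ of every cap.

Choose a compatible almost complex structure on $X$ which is a product on the caps. By \cite{McD90} and Gromov compactness, $[S]$ is represented by a finite union of holomorphic spheres. None of them lies in a torus $F\times\{x\}$, and their total intersection number with each such torus is zero. By positivity of intersections they all miss the interiors of the caps. They therefore lie in $W\subset M$, where their sum is a spherical class of square $-1$.
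\end{proof}

\subsection{The examples}
A \emph{fake projective plane} is a compact complex surface $Y\neq\cc P^2$ with the Betti numbers of $\cc P^2$. Such surfaces exist \cite{Mum79}, and they are quotients of the complex two-ball \cite{Yau77}. In particular they are negatively curved, and their fundamental groups are infinite and residually finite. We write $\overline Y$ for $Y$ with the opposite orientation.

\begin{theorem}\label{th:none}
Let $Y$ be a fake projective plane and let $S$ be a rational homology four-sphere. Then $M=\overline{Y}\#(S^1\times S^3)\#S$ is almost complex, but it admits no generalized complex structure, for any twisting three-form and either orientation.
\end{theorem}
\begin{proof}
We have $b_1=b_2=1$, $\chi=1$ and $\sigma=-1$. Let $\xi$ generate $H^2(M;\zz)$ modulo torsion, so that $\xi^2=-1$. Since $Y$ is negatively curved, it is aspherical and the abelian subgroups of $\pi_1(Y)$ are cyclic. The collapse map $M\to\overline Y$ is an isomorphism on rational $H_2$. Hence:
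\begin{equation}\label{eq:atoroidal}
\text{every map from $S^2$ or $T^2$ to $M$ is zero in $H_2(M;\qq)$.}
\end{equation}

By Wu's criterion \cite[Section 1.4]{GS99}, the first Chern classes of almost complex structures are the integral lifts of $w_2$ with square $2\chi+3\sigma$. Modulo torsion, an integral lift of $w_2$ is an odd multiple of $\xi$. After subtracting an even multiple of $\xi$ its square is $-1=2\chi+3\sigma$. So $M$ is almost complex. For the opposite orientation $2\chi+3\sigma=5$, which is not a square. Thus every almost complex structure on $M$ induces the given orientation and has $c_1=\pm\xi$ modulo torsion.

Suppose that $M$ has a generalized complex structure. There are three cases.

\smallskip
\emph{Type $1$.} The associated Poisson structure has constant rank two, so $TM$ is a sum of two oriented plane bundles. Let their Euler classes be $a\xi$ and $b\xi$ modulo torsion. The signature theorem gives $-3=\langle p_1,[M]\rangle=-a^2-b^2$, which has no integer solutions.

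\smallskip
\emph{Type $2$.} Then $M$ is a complex surface, and it is minimal by \eqref{eq:atoroidal}. It has Kodaira dimension $-\infty$ because $c_1^2<0$, and it is not K\"ahler because $b_1=1$. Its finite unramified covers have the same two properties. By the classification of surfaces \cite{BHPV04}, they are all of class VII and have $b_1=1$. But a connected cover of $Y$ of degree $d>1$ induces a cover of $M$ with $d$ summands $S^1\times S^3$, which is a contradiction.

\smallskip
\emph{Generically symplectic.} Let $C$ be an irreducible component of $Z$, Poincar\'e dual to $n\xi$ modulo torsion. By \eqref{eq:adjunction},
\[
2p_a(C)-2=-n^2\pm n\leq0.
\]
So $\tilde C$ is a sphere or a torus, and $n=0$ by \eqref{eq:atoroidal}. It follows that $p_a(C)=1$. Distinct components have intersection number zero, so they are disjoint. By Proposition~\ref{prop:stabilise}, $M$ has a stable structure.

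The type change locus of this structure is non-empty, because $b_2^+(M)=0$ prevents $M$ from being symplectic. Its components are tori, so they have trivial normal bundles by \eqref{eq:atoroidal}. Proposition~\ref{prop:sphere} now gives a spherical class of square $-1$, which contradicts \eqref{eq:atoroidal}.
\end{proof}

\begin{remark}[Sharpness]
Taking for $S$ the spins of lens spaces gives infinitely many examples, distinguished by $H_1$. All of them have the rational cohomology ring of $\overline{\cc P}{}^2\#(S^1\times S^3)$, which has both a boundary Lefschetz fibration and a stable structure \cite{BCK18}. So the fibration in Theorem~\ref{th:main} cannot be replaced by any condition on the rational cohomology ring. The fundamental group is essential to our argument, and we do not know whether every simply connected closed almost complex four-manifold is generalized complex.
\end{remark}

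\end{document}
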